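# The admissible unitary dual of the infinite-dimensional classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible admissible unitary representations of all classical symmetric pairs of infinite rank, of compact, noncompact and Euclidean type. These include $(U(\infty)\times U(\infty),U(\infty))$ and the motion group $U(\infty)\ltimes H(\infty)$. Every such representation is obtained from Fock representations by Howe duality, as conjectured by Olshanski. One argument covers all cases, and it applies to the unitary group of any finite-dimensional real algebra with involution.

## 1. Introduction

Olshanski and Vershik [OV] describe the ergodic $U(\infty)$-invariant measures on infinite Hermitian matrices. Equivalently, they describe the irreducible *spherical* representations of $U(\infty)\ltimes H(\infty)$. Spherical representations form a small part of the natural unitary dual of an infinite-dimensional pair $(G,K)$. That dual consists of the irreducible *admissible* representations: those in which vectors fixed by tail subgroups of $K$ are dense.

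For the classical pairs of infinite rank, Olshanski [O2] constructed irreducible admissible representations from Fock representations and Howe duality. He conjectured that this construction is exhaustive; see also [O4, §2]. The best previous results that I know are the following.

* Spherical representations were classified in [Vo, VK, Bo, N1, P1, P2, OV].
* Admissible representations of pairs of finite rank were classified in [O1, O3].
* In infinite rank, Nessonov [N2] classified the admissible representations of the complex general linear, symplectic and orthogonal groups. He also treated $GL(\infty)$ over finite-dimensional complex algebras [N3].
* For motion groups, Pickrell [P2] reduced the problem to measure classes and cocycles, and determined the measure classes.
* Okounkov [Ok] solved the analogous problem for the infinite symmetric group.

To my knowledge, the problem was open for the pairs of compact type, including $U(\infty)\times U(\infty)$, and for real groups such as $GL(\infty,\mathbb R)$, $Sp(2\infty,\mathbb R)$ and $U(\infty,\infty)$. Theorem 1 solves it in all these cases. The proof does not use the classification of spherical representations.

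There are three steps. First we prove that admissibility forces differentiability (§4). This turns a representation into a system of operators that create and annihilate pairs of labels (§5). Positivity then forces this system to come from tensor powers of a Hilbert space with a compact symmetry group (§§7–8).

## 2. Statement of results

Hilbert spaces are separable, and inner products are linear in the first argument. Put $E=\ell^2(\mathbb N,\mathbb C)$, with standard basis $(e_i)$.

### The groups

Let $A$ be a finite-dimensional unital real algebra with a real-linear involution $\dagger$, so that $(ab)^\dagger=b^\dagger a^\dagger$. No positivity or semisimplicity is assumed. Let
$$\mathfrak g(n)=\{X\in\operatorname{Mat}_n(A):X_{ji}^\dagger=-X_{ij}\}\supset\mathfrak{so}(n).$$
Let $G(n)$ be the connected, simply connected group with this Lie algebra, and put $G=G_A=\varinjlim G(n)$.

For a $\dagger$-stable unital subalgebra $A_0$, put $K=G_{A_0}$. Its $n$-th *tail* is the subgroup generated by the matrices supported on indices greater than $n$. A continuous unitary representation of $G$ is *$K$-admissible* if the vectors fixed by some tail are dense. For $A_0=\mathbb R$ we simply say *admissible*. Every $K$-admissible representation is admissible.

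The ten pairs of noncompact type arise as follows, with $\mathbb F=\mathbb R,\mathbb C,\mathbb H$.

| Group | $A$ | Involution | $A_0$ |
|---|---|---|---|
| $GL(\infty,\mathbb F)$ | $\mathbb F\oplus\mathbb F$ | $(a,b)\mapsto(\bar b,\bar a)$ | $\mathbb F$ |
| $U(\infty,\infty;\mathbb F)$ | $\operatorname{Mat}_2\mathbb F$ | adjoint for signature $(1,1)$ | $\mathbb F\oplus\mathbb F$ |
| $Sp(2\infty,\mathbb R)$, $Sp(2\infty,\mathbb C)$ | $\operatorname{Mat}_2\mathbb R$, $\operatorname{Mat}_2\mathbb C$ | adjugate | $\mathbb C$, $\mathbb H$ |
| $SO(\infty,\mathbb C)$ | $\mathbb C$ | identity | $\mathbb R$ |
| $SO^*(2\infty)$ | $\mathbb H$ | $a\mapsto i\bar a i^{-1}$ | $\mathbb C$ |

The ten pairs of compact type use the usual adjoint, with $(A,A_0)$ one of
$$(\mathbb F\oplus\mathbb F,\mathbb F),\ (\operatorname{Mat}_2\mathbb F,\mathbb F\oplus\mathbb F),\ (\mathbb C,\mathbb R),\ (\mathbb H,\mathbb C),\ (\operatorname{Mat}_2\mathbb R,\mathbb C),\ (\operatorname{Mat}_2\mathbb C,\mathbb H).$$
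In each case $A=A_0\oplus A_1$ is $\mathbb Z/2$-graded. Setting $A_1A_1=0$ gives the ten Cartan motion groups.

Working with $G$ covers the identity components of the matrix groups and all their coverings. Descent to the matrix groups is described in §9.

### The parameters

A *$*$-representation* of $A$ is a unital representation $\rho$ by complex-linear operators on a Hilbert space with $\rho(a^\dagger)=\rho(a)^*$. There are finitely many irreducible ones, possibly none. Denote their spaces by $V_\rho$.

**(i) A reduced polarized module $L$.** This is a complex Hilbert space $L=L_+\oplus L_-$ with a unital representation $R$ of $A$ by bounded *real*-linear operators preserving $L_\pm$. We require:

* $R(a^\dagger)$ is adjoint to $R(a)$ for the form $\operatorname{Im}\langle\,,\rangle$ on $L_+$ and for $\operatorname{Re}\langle\,,\rangle$ on $L_-$.
* The antilinear part of $R(a)$ is Hilbert–Schmidt.
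* There is no nonzero closed invariant complex subspace on which all $R(a)$ are complex-linear. This is the meaning of *reduced*.

In an orthonormal basis write $R(a)v=x(a)v+c(a)\bar v$, and regard $c(a)$ as a vector of $L\otimes L$. Let $\Gamma_L$ be the group of unitaries that preserve $L_\pm$ and commute with $R(A)$.

**(ii) A Gaussian module $Q$.** This is a finite-dimensional Hilbert space with two commuting $*$-representations $a\mapsto a_1,a_2$, a unitary involution $\beta\mapsto\beta^t$ interchanging them, and a real-linear map $q:A\to Q$. We require
$$q(a)^t=-q(a^\dagger),\qquad q(ab)=a_1q(b)+(b^\dagger)_2\,q(a),$$
and that the vectors $a_1q(b)$ span $Q$.

**(iii) A scalar term.** This is a real-linear map $\lambda:A\to i\mathbb R$ with $\lambda(a^\dagger)=-\lambda(a)$ and
$$\lambda(ab-ba)=2i\operatorname{Im}\big(\langle c(b^\dagger),c(a)\rangle+\langle q(b^\dagger),q(a)\rangle\big).\tag{1}$$

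**(iv) Discrete data.** These are an irreducible unitary representation $\pi$ of $\Gamma_L$ and a family $Y=(Y_\rho)$ of Young diagrams, one for each $V_\rho$.

These data define a representation $T(L,Q,\lambda,\pi,Y)$ on
$$\operatorname{Hom}_{\Gamma_L}\!\big(\pi,\ \operatorname{Sym}(L_+\otimes E)\otimes\Lambda(L_-\otimes E)\big)\ \otimes\ \operatorname{Sym}\big((Q\otimes E\otimes E)^{S_2}\big)\ \otimes\ \bigotimes_\rho \mathbb S_{Y_\rho}(V_\rho\otimes E).\tag{2}$$
The first factor is a Howe-duality component of a Weil representation times a spinor representation. The second is the Gaussian representation of an affine isometric action. The third is a tensor representation, $\mathbb S$ denoting Schur functors. The action is defined precisely in §§5–6.

**Theorem 1.** Let $A$ be any finite-dimensional unital real algebra with involution.

1. $\Gamma_L$ is an at most countable product of compact groups $O(m)$, $U(m)$, $Sp(m)$.
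2. Each $T(L,Q,\lambda,\pi,Y)$ is irreducible and admissible. Two of them are equivalent if and only if their data are isomorphic.
3. Every admissible factor representation of $G_A$ is a multiple of one of them. In particular, they exhaust the irreducible admissible representations.
4. $T(L,Q,\lambda,\pi,Y)$ is $K$-admissible if and only if $c$, $q$ and $\lambda$ vanish on $A_0$.

Here are two basic cases in explicit form.

**Corollary 2.**

(a) The irreducible admissible representations of $(U(\infty)\times U(\infty),U(\infty))$ are in bijection with triples consisting of:

* an extreme character of $U(\infty)$, with Voiculescu parameters $(\alpha^\pm,\beta^\pm,\gamma^\pm)$;
* an irreducible representation of $\prod_{y\ne0,1}U(m(y))$, where $m(y)$ is the multiplicity of $y$ among the numbers $1+\alpha_k^+,\ 1-\beta_k^+,\ \beta_k^-,\ -\alpha_k^-$;
* four Young diagrams.

(b) The irreducible admissible representations of $(U(\infty)\ltimes H(\infty),U(\infty))$ are in bijection with triples consisting of:

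* an ergodic measure, with parameters $(\gamma_1,\gamma_2,(x_k))$ as in [OV];
* an irreducible representation of $\prod_{y\neq0}U(m(y))$, where $m(y)=\#\{k:x_k=y\}$;
* two Young diagrams.

## 3. Preliminaries

Let $T$ be an admissible representation on $H$. For finitely supported real vectors $u,v$, let $F_{uv}(a)$ be the skew-adjoint generator corresponding to $a\,uv^{\mathsf T}-a^\dagger vu^{\mathsf T}$. Write $F_{ij}=F_{e_ie_j}$. Then $F_{ji}(a)=-F_{ij}(a^\dagger)$ and
$$[F_{ij}(a),F_{kl}(b)]=\delta_{jk}F_{il}(ab)-\delta_{jl}F_{ik}(ab^\dagger)-\delta_{ik}F_{jl}(a^\dagger b)+\delta_{il}F_{jk}(a^\dagger b^\dagger).\tag{3}$$

The kernel of $\operatorname{Spin}(\infty)\to SO(\infty)$ lies in every tail, so $SO(\infty)$ acts on $H$. The action extends to $O(\infty)$ by letting a reflection in a distant coordinate fix a given tail-invariant vector. We have $kF_{uv}(a)k^{-1}=F_{ku,kv}(a)$ for $k\in O(\infty)$.

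We use the **Kirillov–Olshanski theorem** [Ki, O1, Nb]: a continuous unitary representation of $O(\infty)$ with dense tail-invariant vectors is a direct sum of subrepresentations of the $E^{\otimes d}$. Moreover, $\operatorname{Hom}_{O(\infty)}(E^{\otimes d},E^{\otimes d'})$ is $\mathbb C[S_d]$ if $d=d'$, and is zero otherwise.

Thus $H$ carries number operators $n_i$, which count the tensor factors equal to $e_i$. Let $H^{\rm fin}$ be the algebraic sum of their joint eigenspaces. For a finite set $I$, let $M(I)$ be the eigenspace with $n_i=1$ on $I$ and $n_i=0$ off $I$. With $M_d=M(\{1,\dots,d\})$,
$$H=\bigoplus_{d\ge0}(M_d\otimes E^{\otimes d})^{S_d}.\tag{4}$$
Here $\xi\in M_d$ corresponds to $\sqrt{d!}\,\Pi(\xi\otimes e_1\otimes\dots\otimes e_d)$, where $\Pi$ is the symmetrizer.

For a tuple $I=(i_1,\dots,i_d)$ of *labels*, write $e_I=e_{i_1}\otimes\dots\otimes e_{i_d}$. Call $I$ *simple* if its entries are distinct. Each $\xi\in M_d$ determines a bounded intertwiner $J_\xi:E^{\otimes d}\to H$ with $J_\xi e_{(1,\dots,d)}=\xi$. The vectors $J_\xi e_I$ span $H^{\rm fin}$.

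The next lemma is the first fundamental theorem of invariant theory [W].

**Lemma 3.** Let $\Psi$ be an $O(N)$-invariant multilinear form in $2r$ vectors of $\mathbb R^N$, where $N\ge r$. Then
$$\Psi(v_1,\dots,v_{2r})=\sum_{P}\Psi_P\prod_{\{k,l\}\in P}\langle v_k,v_l\rangle ,$$
where $P$ runs over pairings. The coefficient $\Psi_P$ is the value of $\Psi$ when the pairs of $P$ are assigned distinct basis vectors. Invariant forms in an odd number of vectors vanish.

So an invariant form is determined by its values on *paired labellings*, in which every label used occurs exactly twice.

The following asymptotic function is also standard; compare [O2, N2].

**Lemma 4.** Let $T$ be an admissible factor representation. For $g\in G(r)$ and a simple $r$-tuple $I$, let $g^I$ be the copy of $g$ on the labels $I$. There is a scalar $\varphi(g)$ such that
$$\langle T(g^I)\xi,\eta\rangle=\varphi(g)\langle\xi,\eta\rangle$$
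whenever $\xi,\eta\in H^{\rm fin}$ are killed by all $n_i$, $i\in I$. The function $\varphi$ is multiplicative on elements with disjoint labels.

*Proof.* By permutation invariance, the left side does not depend on such $I$. Hence $T(g^I)$ has a weak limit as $I$ moves to infinity. The limit lies in $T(G)''\cap T(G)'$, so it is scalar. For multiplicativity, move two sets of labels to infinity one after the other. ∎

## 4. Admissibility forces differentiability

A vector is $C^1$ for a Lie group if it lies in the domains of the generators of a basis of the Lie algebra. It then lies in the domain of every generator.

**Proposition 5.** Let $T$ be an admissible factor representation. Every vector of $H^{\rm fin}$ is $C^1$ for every $G(N)$. For $i\ne j$, the operator $F_{ij}(a)$ is bounded on each $M_d$.

Fix a basis of $A$ and a $\dagger$-invariant norm. Constants $C$ depend only on $A$ and $d$. In the next two lemmas, $G(N)$ and $O(N)$ act unitarily on a Hilbert space, and we assume only that $kF_{uv}(a)k^{-1}=F_{ku,kv}(a)$.

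**Lemma 6.** Let $N\ge d+4$. Let $J$ be an $O(N)$-equivariant map from $(\mathbb R^N)^{\otimes d}$ to the $C^1$ vectors, and put $\eta=Je_{(1,\dots,d)}$. For $p=0,1,2$, let $b_p$ be the maximum of $\|F_{ij}(a)Je_I\|$ over $\|a\|\le1$, $i\neq j$, and simple $I$ containing at most $p$ of the labels $i,j$. Then
$$b_2\le C(b_0+\|\eta\|).\tag{5}$$
For orthonormal $u,v$ and $\|a\|\le 1$,
$$\Big|\,\|F_{uv}(a)\eta\|^2-\|F_{d+1,d+2}(a)\eta\|^2\Big|\le Cb_2^2\sum_{r\le d}(|u_r|+|v_r|).\tag{6}$$

*Proof.* Expand $\|F_{ij}(a)Je_I\|^2$ by Lemma 3. It is a sum of at most $C$ numbers of the form
$$\kappa=\langle F_{ij}(a)Je_I,\ F_{kl}(a)Je_{I'}\rangle,$$
with new labels that form a paired labelling. Here $i\ne j$, $k\ne l$, and $I,I'$ are simple. We use the identity
$$\langle X\xi,Y\xi'\rangle=\langle Y\xi,X\xi'\rangle+\langle[X,Y]\xi,\xi'\rangle,\tag{7}$$
which holds for smooth vectors and extends to $C^1$ vectors by smoothing.

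First consider $b_2$. Unless $i,j\in I$ and $k,l\in I'$, we have $|\kappa|\le b_1b_2$. In that remaining case the four labels are distinct, $k,l\notin I$, and $i,j\notin I'$. The two generators commute, so (7) gives $|\kappa|\le b_0^2$. Hence $b_2\le Cb_1$.

Next consider $b_1$. By symmetry assume that the original label $j$ is outside $I$. Its two occurrences must be paired with each other, so in $\kappa$ we have $l=j\notin I\cup I'$. Unless $i\in I$ and $k\in I'$, we have $|\kappa|\le b_0b_1$. In that remaining case $i\ne k$, $i\notin I'$ and $k\notin I$. Now (7) and (3) give $|\kappa|\le b_0^2+Cb_2\|\eta\|$. Thus $b_1^2\le Cb_1(b_0+\|\eta\|)$, which proves (5).

Finally expand $\|F_{uv}(a)\eta\|^2$. One term is $\|F_{d+1,d+2}(a)\eta\|^2$. Every other nonzero term has a coefficient $\kappa$ as above and contains a factor $u_r$ or $v_r$ with $r\le d$. This gives (6). ∎

Put $Z=F_{uv}(a)$. Let $\mathbb E$ denote the average over orthonormal pairs $u,v\in\mathbb R^N$, together with the sum over the basis elements $a$. The operator
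$$D=D_N=-\mathbb E Z^2$$
is nonnegative and commutes with $O(N)$. Average (6), use $\mathbb E|u_r|\le CN^{-1/2}$, and apply (5). For large $N$ and smooth $J$ we obtain
$$\|F_{uv}(a)\eta\|^2\le C\big(\langle D\eta,\eta\rangle+\|\eta\|^2\big)\qquad(u,v\text{ orthonormal},\ \|a\|\le1).\tag{8}$$

**Lemma 7.** For all large $N$ and all smooth vectors $\eta$,
$$W^2:=\mathbb E\|Z^2\eta\|^2\le C\big(\|D\eta\|^2+\langle D\eta,\eta\rangle\big).$$

*Proof.* Let $G(N)$ act pointwise on $L^2(O(N);H)$, and let $O(N)$ act by $(kf)(k')=k\,f(k^{-1}k')$. The smooth vector $\Omega(k)=k\eta$ is $O(N)$-fixed. Apply (5) with $d=2$ to $J(u\otimes v)=F_{uv}(a)\Omega$. This gives
$$W^2\le C\Big(\sum_{a,b}\|F_{34}(b)F_{12}(a)\Omega\|^2+\langle D\eta,\eta\rangle\Big).\tag{9}$$

For two orthonormal pairs $(u,v)$ and $(u',v')$, put
$$\Phi=\sum_{a,b}\langle F_{uv}(a)^2\Omega,\ F_{u'v'}(b)^2\Omega\rangle .$$
By Lemma 3, $\Phi$ is a polynomial of degree at most 4 in the $2\times2$ matrix $S$ of inner products between the two pairs. The matrix $S$ ranges over all real contractions, and $|\Phi|\le CW^2$. Therefore $|\Phi(S)-\Phi(0)|\le CW^2\|S\|$.

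The sum in (9) is $\Phi(0)$. For independent random pairs, the mean of $\Phi$ is $\|D\eta\|^2$ and the mean of $\|S\|$ is at most $2N^{-1/2}$. So $\Phi(0)\le\|D\eta\|^2+CN^{-1/2}W^2$. For large $N$ the last term is absorbed into the left side of (9). ∎

We also need that $1+t^2D$, for $t>0$, has dense range on the smooth vectors. This is standard for sums of squares $D=-\sum X_k^2$ (see [J]), and here is a short proof. Suppose $\psi$ is orthogonal to the range and $\eta$ is smooth. The bounded function $f(g)=\langle T(g)\eta,\psi\rangle$ satisfies $t^2\sum\tilde X_k^2f=f$, where the $\tilde X_k$ are right-invariant vector fields. The corresponding invariant diffusion $g_\tau$ does not explode, so $e^{-\tau}f(g_\tau)$ is a bounded martingale tending to zero. Hence $f=0$, and so $\psi=0$.

*Proof of Proposition 5.* Call $\xi\in M_d$ *good* if it lies in the domain of $F_{uv}(a)$ for all $a$ and all orthonormal $u,v$.

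**Step 1: good vectors are dense in $M_d$.** Fix $\xi\in M_d$ and $0<t\le1$. Define a seminorm by
$$\delta_{N,t}(\psi)^2=\mathbb E\,\|tZ(1-t^2Z^2)^{-1/2}\psi\|^2=\tfrac12\,\mathbb E\int_0^\infty e^{-\tau}\|e^{\tau tZ}\psi-\psi\|^2\,d\tau .$$
It is at most $C\|\psi\|$. An orthogonal map fixing $e_1,\dots,e_d$ moves any pair $u,v$ into $\mathbb R^{d+2}$, and such a map fixes $\xi$. Continuity of $T$ on $G(d+2)$ therefore gives
$$\varepsilon(t):=\sup_N\delta_{N,t}(\xi)\longrightarrow0\qquad(t\to0).$$

Choose a linear map $J_N$ from $(\mathbb R^N)^{\otimes d}$ to the $G(N)$-smooth vectors such that $\|(1+t^2D)J_N-J_\xi\|\le1/N$ on this space. By averaging over $O(N)$, make $J_N$ equivariant. Put
$$\eta=J_Ne_{(1,\dots,d)},\qquad\xi'=(1+t^2D)\eta,\qquad\sigma^2=t^2\langle D\eta,\eta\rangle+t^4\|D\eta\|^2 .$$
By the spectral theorem for $Z$, Cauchy–Schwarz and Lemma 7,
$$\sigma^2=\langle\xi',t^2D\eta\rangle\le\delta_{N,t}(\xi')\,\big(t^2\langle D\eta,\eta\rangle+t^4W^2\big)^{1/2}\le C\,\delta_{N,t}(\xi')\,\sigma .$$
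Hence $\sigma\le C(\varepsilon(t)+1/N)$. Moreover $\|\xi'-\eta\|\le\sigma$ and $\langle D\eta,\eta\rangle\le\sigma^2/t^2$.

The maps $J_N$ are uniformly bounded. For fixed $t$, take a weakly convergent subsequence as $N\to\infty$. Its limit is an $O(\infty)$-intertwiner, so it equals $J_{\xi_t}$ for some $\xi_t\in M_d$. We have $\|\xi_t-\xi\|\le C\varepsilon(t)$. By (8), the norms $\|F_{uv}(a)\eta\|$ stay bounded as $N\to\infty$. Closed operators have weakly closed graphs, so $\xi_t$ is good.

**Step 2: if $\xi$ is good, every $J_\xi e_I$ is $C^1$.** For $i\ne j$,
$$F_{ii}(a)-F_{jj}(a)=F_{uv}(a-a^\dagger),\qquad u,v=(e_i\pm e_j)/\sqrt2 .\tag{10}$$
By Lemma 4, a generator whose labels are unoccupied has a spectral distribution that does not depend on the unit vector. Call this its *asymptotic law*. Nonzero good vectors exist, so the asymptotic laws of $F_{12}(a)$ and of $F_{11}(a)-F_{22}(a)$ have finite second moments. The latter is the law of the difference of two independent copies of the asymptotic law of $F_{11}(a)$. So that law also has finite second moment.

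It follows that $\xi$ lies in the domain of $F_{jj}(a)$ for $j>d$, and by (10) for all $j$. Thus $\xi$ is $C^1$. By equivariance, so is $J_\xi w$ whenever $w$ is a tensor product of mutually orthogonal, finitely supported real vectors.

Now let $I$ be arbitrary, and let $n$ exceed its entries. The Gram matrix of $e_{i_1},\dots,e_{i_d}$ has norm at most $d$. So there are vectors $f_r$, supported beyond $n$, such that the $e_{i_r}+f_r$ are orthogonal of length $\sqrt d$. Move the $f_r$ to infinity by permutations fixing $1,\dots,n$. The vectors $J_\xi\bigotimes_r(e_{i_r}+f_r)$ have constant $G(n)$-graph norms and converge weakly to $J_\xi e_I$. Hence $J_\xi e_I$ is $C^1$ for $G(n)$.

**Step 3: every $\xi\in M_d$ is good.** For good $\xi$, Step 2 allows us to apply Lemma 6 to $J_\xi$. Lemma 4 gives $b_0\le C_T\|\xi\|$, with $C_T$ independent of $\xi$. By (5) and (6), each $F_{uv}(a)$ is bounded on the dense subspace of good vectors. These operators are closed, so all of $M_d$ is good. Step 2 completes the proof. ∎

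## 5. Representations as systems

A *system* $M$ consists of:

* Hilbert spaces $M(I)$ for finite $I\subset\mathbb N$, with functorial unitary relabelling maps for bijections;
* operators $x_i(a)$ on $M(I)$ for $i\in I$;
* *creation* operators $c_{ij}(a):M(I)\to M(I\cup\{i,j\})$ for distinct $i,j\notin I$;
* a real-linear map $\lambda:A\to i\mathbb R$.

The operators are real-linear in $a$, compatible with relabelling, and bounded uniformly in $I$. Adjoints of creations are called *annihilations*. Write $[i\to k]$ for the relabelling of $i$ as $k$. The axioms are:

**(S0)** $x_i(1)=1$, $\ x_i(a)^*=x_i(a^\dagger)$, $\ c_{ji}(a)=-c_{ij}(a^\dagger)$, $\ \lambda(a^\dagger)=-\lambda(a)$.

**(S1)** Operators $x$, $c$, $c^*$ with disjoint labels commute.

**(S2)** $x_i(a)x_i(b)-x_i(ab)=c_{kj}(b^\dagger)^*\,c_{ij}(a)\,[i\to k]$.

**(S3)** $c_{ij}(ab)=x_i(a)c_{ij}(b)+x_j(b^\dagger)c_{ij}(a)$.

**(S4)** $c_{ij}(a)^*c_{ij}(b^\dagger)-c_{ij}(b^\dagger)^*c_{ij}(a)=\lambda(ab-ba)$.

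A morphism between systems with the same $\lambda$ is a uniformly bounded family of maps commuting with relabellings and with $x,c,c^*$.

Given a system, define $H$ by (4). On vectors $\psi$ of degree $d$ put
$$X_{uv}(a)=\sum_{r=1}^dx_r(a)\otimes(uv^{\mathsf T})_r,\qquad C_{uv}(a)\psi=\sqrt{(d+1)(d+2)}\ \Pi\big(c_{d+1,d+2}(a)\psi\otimes u\otimes v\big),$$
$$F_{uv}(a)=\lambda(a)\langle u,v\rangle+X_{uv}(a)-X_{uv}(a)^*+C_{uv}(a)-C_{uv}(a)^*.\tag{11}$$

**Proposition 8.** For every system, (11) integrates to an admissible representation of $G$. Intertwiners correspond to morphisms of systems. Every admissible factor representation comes from a system.

*Proof.* We first show that, given (S0), the operators (11) satisfy (3) on $H^{\rm fin}$ if and only if (S1)–(S4) hold. This equivalence does not use uniformity of the bounds.

By Lemma 3, it suffices to test (3) between $J_\xi e_I$ and $J_{\xi'}e_{I'}$ on paired labellings. If a label occurs twice in $I$ or twice in $I'$, both sides vanish, because its number operator commutes with the generators involved. If $i=j$, then $F_{ii}(a)$ contributes the scalar $\lambda(a)$, and again both sides vanish. The case $k=l$ is the same.

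In the remaining cases, $F_{ij}(a)$ changes each of $n_i,n_j$ by $\pm1$. Between the spaces $M(I)$ its four components are
$$c_{ij}(a),\qquad -c_{ij}(a)^*,\qquad x_i(a)[j\to i],\qquad -x_j(a^\dagger)[i\to j].\tag{12}$$
Using $F_{ji}(a)=-F_{ij}(a^\dagger)$, we are left with three cases.

* *No common label.* The relation is (S1).
* *One common label.* The relation is $[F_{ij}(a),F_{jk}(b)]=F_{ik}(ab)$, with $j$ unoccupied at both ends. Its component moving $k$ to $i$ is (S2). Its component creating $i,k$ is (S3). The other two components are their adjoints.
* *Two common labels.* The relation is $[F_{ij}(a),F_{ji}(b)]=F_{ii}(ab)-F_{jj}(ba)$, with $i,j$ unoccupied at both ends. This is (S4).

For a system, (11) raises the degree by at most 2 and has norm $O(d+1)$ in degree $d$. So $H^{\rm fin}$ is a dense invariant space of analytic vectors. By Nelson's theorem [Ne], the action integrates uniquely to each $G(n)$, and $H^{\rm fin}$ is a core for every generator. Since $x(1)=1$, $c(1)=0$ and $\lambda(1)=0$, the algebra $\mathfrak{so}(\infty)$ acts in the standard way. Thus the representation is admissible.

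An intertwiner commutes with $O(\infty)$, so it comes from maps of the spaces $M(I)$. These maps commute with the components (12). Conversely, a morphism intertwines the generators on a core, and hence intertwines the representations.

Finally, let $T$ be an admissible factor representation. By Proposition 5, the compressions of $F_{ij}(a)$, $i\ne j$, between the spaces $M(I)$ are bounded. Define $c$ and $x$ from them by (12). By Lemma 4, for $i\notin I$ the compression of $F_{ii}(a)$ to $M(I)$ is a scalar $\lambda(a)$. Skew-adjointness and $F_{ji}(a)=-F_{ij}(a^\dagger)$ give (S0).

The true generators agree with (11) on paired labellings with $I,I'$ simple. If a label occurs twice in $I$, move it to infinity. The matrix coefficient stays constant while $J_\xi e_I\to0$ weakly, so the coefficient is zero. The same holds for $I'$. By Lemma 3, the generators therefore equal (11) on $H^{\rm fin}$. In particular they preserve $H^{\rm fin}$, and (3) gives (S1)–(S4).

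Lemma 4 bounds $c_{ij}(a)$ uniformly in $I$. Let $r$ be the maximum of $\|x_i(a)\|$ on $M(I)$ over $\|a\|\le1$. Then (S2) with $b=a^\dagger$ gives $r^2\le Cr+C_T$. So $x$ is uniformly bounded too. ∎

We say that a system has *scalar loops* if every operator $c_{ij}(b)^*\,w\,c_{ij}(a)$ is a scalar independent of $I$, where $w$ is a product of operators $x_i(\cdot)$ and $x_j(\cdot)$.

The system of a factor representation has scalar loops. Indeed, such an operator does not depend on the choice of the new labels $i,j$. By (S1) it is an endomorphism of the system. It also commutes with every endomorphism, so it is scalar.

## 6. The model systems

**The system $M^L$.** Give $L_+$ even parity and $L_-$ odd parity, and let $s=\pm1$ on $L_\pm$. Put $M^L(I)=L^{\otimes I}$, with the Koszul sign rule for permutations. Let $x_i(a)$ act on the $i$-th factor, and let $c_{ij}(a)$ insert the even tensor $c(a)$.

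Regard even tensors $\beta,\gamma\in L\otimes L$ as matrices. The flip of $\beta$ is $s\beta^{\mathsf T}$, and
$$\gamma_{kj}^*\,\beta_{ij}\,[i\to k]=(s\beta\gamma^*)_i .\tag{13}$$
The conditions on $x$ and $c$ in (S0) become $x(a^\dagger)=x(a)^*$ and $c(a^\dagger)=-s\,c(a)^{\mathsf T}$. These are the adjointness conditions on $R$. Axioms (S2) and (S3) become
$$x(ab)=x(a)x(b)+c(a)\overline{c(b)},\qquad c(ab)=x(a)c(b)+c(a)\overline{x(b)}.$$
Together they say exactly that $R(ab)=R(a)R(b)$.

**The system $M^Q$.** Let $M^Q(I)$ be the orthogonal sum, over perfect matchings of $I$, of the tensor product of one copy of $Q$ for each pair. Reversing the order of a pair acts by $t$. The operator $x_i(a)$ acts by $a_1$ or $a_2$ on the pair containing $i$. The operator $c_{ij}(a)$ adds the pair $(i,j)$ with the vector $q(a)$. Both sides of (S2) vanish, and (S3) is the identity imposed on $q$.

**The system $M^Y$.** Put $d_\rho=|Y_\rho|$ and $d=\sum d_\rho$. Let $M^Y$ vanish outside degree $d$. In degree $d$, induce $\bigotimes_\rho(V_\rho^{\otimes d_\rho}\otimes[Y_\rho])$ from $\prod S_{d_\rho}$ to $S_d$, where $[Y_\rho]$ is the irreducible $S_{d_\rho}$-module of shape $Y_\rho$. Let $x_i$ act on the $i$-th factor, and put $c=0$. By Clifford theory, these are the distinct irreducible modules for $d$ commuting $*$-representations of $A$ permuted by $S_d$.

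**Their product.** Put
$$(M^L\otimes M^Q\otimes M^Y)(I)=\bigoplus_{I=I_1\sqcup I_2\sqcup I_3}M^L(I_1)\otimes M^Q(I_2)\otimes M^Y(I_3).$$
Here $x_i$ acts in the factor containing $i$, and $c_{ij}$ is the sum of the creations of the factors. Axioms (S0)–(S3) are inherited from the factors, and (S4) is (1). So this is a system with scalar loops, and $\Gamma_L$ acts on it by automorphisms.

We define $T(L,Q,\lambda,\pi,Y)$ by applying (11) to the multiplicity system of $\pi$. By (4), its Hilbert space is (2).

## 7. The structure of a system with scalar loops

Let $M\neq0$ have scalar loops. Let $\mathcal A$ be the $C^*$-algebra generated by the families $x_1(a)$, with the supremum norm over $I$. Each $y\in\mathcal A$ gives operators $y_i$.

Let $\mathcal B$ be the closed span of the families $y_1y'_2c_{12}(a)$. Each $\beta\in\mathcal B$ gives creations $\beta_{ij}$. Since loops are scalar, $\mathcal B$ is a Hilbert space in the operator norm. It carries commuting $*$-representations $y_1,y_2$ of $\mathcal A$ and a unitary flip $t$. We have
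$$y_i\beta_{ij}=(y_1\beta)_{ij},\quad\beta_{ji}=(\beta^t)_{ij},\quad\gamma_{ij}^*\beta_{ij}=\langle\beta,\gamma\rangle,\quad\gamma_{kj}^*\beta_{ij}[i\to k]=z(\beta,\gamma)_i,\tag{14}$$
where the last formula defines $z$. By (S1),
$$z(y_1\beta,y_1'\gamma)=y\,z(\beta,\gamma)\,y'^*,\qquad z(y_2\beta,\gamma)=z(\beta,y_2^*\gamma),\qquad z(\beta,\gamma)^*=z(\gamma,\beta).\tag{15}$$
Also $\|z(\beta,\gamma)\|\le\|\beta\|\|\gamma\|$.

By (S3), the vectors $y_1c(a)$ span a dense subspace of $\mathcal B$. So (S2) shows that $z(\beta,\gamma)\in\mathcal A$. The closed span $\mathcal I$ of these elements is the closed ideal generated by the elements $x(a)x(b)-x(ab)$. Hence $\mathcal A/\mathcal I$ is finite-dimensional, and its irreducible modules are among the $V_\rho$.

Evaluate $\gamma_{kj}^*\beta_{ij}\beta'_{kl}$ before and after commuting the two creations. This gives the key identity
$$z(\beta,\gamma)_1\,\beta'=z(\beta'^{\,t},\gamma^t)_2\,\beta .\tag{16}$$

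**Normal ordering.** Using (S1) and (14), any product of operators $y_i$, creations, annihilations and relabellings can be rewritten with all creations on the left and all annihilations on the right. The rewriting depends only on $\mathcal A$, $\mathcal B$ and the operations in (14).

The next lemma is modelled on Okounkov's proof of discreteness of the Thoma measure [Ok].

**Lemma 9.** $\mathcal I\cong\bigoplus_\alpha\mathcal K(V_\alpha)$, an at most countable direct sum of algebras of compact operators.

*Proof.* Let $z=z(\beta,\beta)$. For mutually orthogonal positive contractions $y^{(n)}\in\mathcal A$, (15) gives
$$\sum_n\|y^{(n)}zy^{(n)}\|\le\sum_n\|y_1^{(n)}\beta\|^2\le\|\beta\|^2.\tag{17}$$
Take the $y^{(n)}$ to be bump functions of $z$. It follows that the sum of $|r|$ over the spectrum of $z$ is finite. So every nonzero spectral value $r$ is isolated, and its spectral projection $p$ lies in $\mathcal I$.

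By (17), $p\mathcal Ap$ contains at most $\|\beta\|^2/|r|$ mutually orthogonal positive elements of norm one. Hence $p\mathcal Ap$ is finite-dimensional. By polarization, $\mathcal I$ is therefore the closed span of projections $e$ with $e\mathcal Ae=\mathbb Ce$. Each such $e$ generates an ideal isomorphic to the compact operators on the Hilbert space $\mathcal Ae$. Two of these ideals are equal or orthogonal. ∎

The action of $\mathcal I$ on $V_\alpha$ extends uniquely to $\mathcal A$. Every $*$-representation of $\mathcal A$ is a direct sum of copies of the $V_\alpha$ and the $V_\rho$. We call the indices $\alpha$ and $\rho$ *colours*. For each colour $\kappa$ fix a unit vector $v_\kappa\in V_\kappa$. Let $p_\kappa$ be the corresponding minimal projection in the weak closure of $\mathcal A$. Note that $p_\alpha\in\mathcal I$.

By (16), the closed spans of $\mathcal I_1\mathcal B$ and $\mathcal I_2\mathcal B$ coincide. Call this space $\mathcal B'$, and let $\mathcal B''$ be its orthogonal complement. By (15) and (16),
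$$\beta\in\mathcal B''\iff z(\beta,\gamma)=0\ \text{ for all }\gamma.\tag{18}$$

**Lemma 10.** There are an involution $\alpha\mapsto\bar\alpha$, signs $s_\alpha=s_{\bar\alpha}$, and vectors $\beta_\alpha$ spanning $(p_\alpha)_1(p_{\bar\alpha})_2\mathcal B$ such that
$$\mathcal B'\cong\bigoplus_\alpha V_\alpha\otimes V_{\bar\alpha}\otimes\mathbb C\beta_\alpha,\qquad z(\beta_\alpha,\beta_\alpha)=s_\alpha p_\alpha .$$
If $\bar\alpha\ne\alpha$, then $\beta_\alpha^t=\beta_{\bar\alpha}$. If $\bar\alpha=\alpha$, then $\beta_\alpha^t=t_\alpha\beta_\alpha$ with $t_\alpha=\pm1$.

The number $m_\alpha=\|\beta_\alpha\|^2$ is a positive integer. It is even if $\bar\alpha=\alpha$ and $s_\alpha t_\alpha=-1$.

*Proof.* Put $p=p_\alpha$. By (15), $p_1\mathcal B\ne0$. This space lies in $\mathcal B'$. So there are a colour $\bar\alpha$ and a vector $\beta\ne0$ fixed by both $p_1$ and $\bar p_2$, where $\bar p=p_{\bar\alpha}$.

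By (18), some $w=z(\beta,\gamma)$ is nonzero. Since $pw=w$, the element $z(\beta,w_1\gamma)=ww^*$ is a nonzero multiple of $p$. Replace $\gamma$ by a multiple of $\bar p_2w_1\gamma$. Then $z(\beta,\gamma)=p$, and $\gamma$ is fixed by $p_1$ and $\bar p_2$.

For any $\beta'\in p_1\mathcal B$, (16) now gives $\beta'=z(\beta'^{\,t},\gamma^t)_2\beta$. Thus $p_1\mathcal B=\mathcal I_2\beta$ is a single copy of $V_{\bar\alpha}$. Hence $\bar\alpha$ is unique and $p_1\bar p_2\mathcal B=\mathbb C\beta$. Applying the flip shows that $\alpha\mapsto\bar\alpha$ is an involution.

Since $\gamma\in\mathbb C\beta$, we can rescale $\beta$ so that $z(\beta,\beta)=s_\alpha p$ with $s_\alpha=\pm1$. Then (16) gives $z(\beta^t,\beta^t)=s_\alpha\bar p$. This proves everything except the assertions on $m_\alpha$.

For these we use the positivity argument familiar from the theory of particle statistics [DHR]. Let $B$ be a product of $k$ creations $\beta_\alpha$ on disjoint labels. Let $\Pi'$ be the average of $(-s_\alpha)^{|\sigma|}\sigma$ over the permutations of their $k$ first labels, where $|\sigma|$ is the parity. Then $\Pi'$ is an orthogonal projection, so $B^*\Pi'B\ge0$. By (14), this scalar is a polynomial in $m_\alpha$ that depends only on $k$, on the signs, and on whether $\bar\alpha=\alpha$.

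We can compute the polynomial in a tensor model. Take spaces $W_\alpha,W_{\bar\alpha}\cong\mathbb C^m$ of parity $s_\alpha$, and a tensor $\omega_\alpha\in W_\alpha\otimes W_{\bar\alpha}$ whose matrix is unitary. If $\bar\alpha=\alpha$, require $\omega_\alpha^{\mathsf T}=s_\alpha t_\alpha\omega_\alpha$. Such models exist for all even $m$, and by (13) they satisfy the same relations. In them $\Pi'$ is the ordinary antisymmetrizer, so the polynomial is $\binom mk$. Its nonnegativity for all $k$ forces $m_\alpha$ to be an integer.

If $\bar\alpha=\alpha$ and $s_\alpha t_\alpha=-1$, average instead over the permutations of all $2k$ labels. In the model, $\Pi'B$ is then a fixed multiple of the $k$-th exterior power of a symplectic form. So the polynomial is a positive multiple of $\binom{m/2}k$. Hence $m_\alpha/2$ is an integer. ∎

### The data attached to a system

By Lemma 10 we may choose $W_\alpha$ and $\omega_\alpha$ as in its proof, with $\dim W_\alpha=m_\alpha$. For $\bar\alpha\ne\alpha$, take $\omega_{\bar\alpha}$ to be the flip of $\omega_\alpha$. These choices are unique up to unitary changes of basis. Put
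$$L=\bigoplus_\alpha V_\alpha\otimes W_\alpha,\qquad Q=\mathcal B''.\tag{19}$$
The assignment $\beta_\alpha\mapsto v_\alpha\otimes v_{\bar\alpha}\otimes\omega_\alpha$ extends to an isometry $\mathcal B'\to L\otimes L$. It respects both actions of $\mathcal A$ and the flip. By (13) and (15), it also respects $z$.

Split the vector $c_{12}(a)\in\mathcal B'\oplus\mathcal B''$ into its components $c(a)\in L\otimes L$ and $q(a)\in Q$. By (S0)–(S4), (18) and §6, $L$ is a polarized module, $Q$ is a Gaussian module, and (1) holds.

In a polarized module, (13) shows that the subspace killed by $\mathcal I$ is the largest closed invariant subspace on which $R$ is complex-linear. So a polarized module is reduced exactly when $\mathcal I$ acts nondegenerately. In particular, the module $L$ in (19) is reduced.

We have attached data $(L,Q,\lambda)$ to $M$. By construction, $\mathcal A$ and $\mathcal B$ act with the same relations (14) on $M$ and on $M^L\otimes M^Q\otimes M^Y$, whenever $Y$ involves only modules $V_\rho$ of $\mathcal A/\mathcal I$.

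Passing to a nonzero subsystem does not change these data. Indeed, $\mathcal B$ is unchanged. The algebra $\mathcal A$ is replaced by a quotient through which its action on $\mathcal B$ factors. By Lemma 10 that action is faithful on $\mathcal I$, so $\mathcal I$ is unchanged as well.

## 8. Proof of Theorem 1

### Part 1 and recovery of the data

Start with any data, and apply §7 to $M^L\otimes M^Q\otimes M^Y$. Since $L$ is reduced, $\mathcal I$ acts nondegenerately on $L$. It acts by zero on the other two factors. Hence $\mathcal B'\subset L\otimes L$, $\mathcal B''=Q$, and $L=\bigoplus V_\alpha\otimes p_\alpha L$.

By (13), $s\beta_\alpha\beta_\alpha^*=s_\alpha$ on $p_\alpha L$. So $p_\alpha L$ has parity $s_\alpha$ and dimension $m_\alpha$, and $\beta_\alpha$ is a unitary matrix. Thus (19) recovers the original $L$ and $Q$.

An element of $\Gamma_L$ is a family of unitaries of the $W_\alpha$ that fixes every $\omega_\alpha$. A pair $\alpha\ne\bar\alpha$ contributes $U(m_\alpha)$. A colour $\alpha=\bar\alpha$ contributes $O(m_\alpha)$ or $Sp(m_\alpha/2)$, according as $\omega_\alpha$ is symmetric or antisymmetric. This proves part 1.

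### Part 2

The representation $\bigoplus W_\alpha$ of $\Gamma_L$ is faithful and self-dual. So every $\pi$ occurs in some $L^{\otimes I}$, and (2) is nonzero.

Let $\Phi$ be an endomorphism of $M^L\otimes M^Q\otimes\bigoplus_YM^Y$. It commutes with the support projection of $\mathcal I$ at each label. This projection records whether the label belongs to $M^L$. Hence $\Phi$ commutes separately with the creations and annihilations of $M^L$ and of $M^Q$.

The joint kernel of the annihilations of $M^Q$ is $M^L\otimes\bigoplus_YM^Y$, and it generates the whole system. So $\Phi$ is determined by its restriction to this kernel. The $M^Y$ are irreducible and inequivalent, so this restriction is $\bigoplus_Y\Phi_Y\otimes1$. Each $\Phi_Y$ commutes with all operators of $M^L$.

Now use the first fundamental theorem for $O(m)$, $Sp(m)$ and $U(m)$ [W]. It says that the $\Gamma_L$-maps between tensor products of the $W_\alpha$ are spanned by compositions of permutations with insertions and contractions of the $\omega_\alpha$. Also $\mathcal I=\bigoplus\mathcal K(V_\alpha)$. Hence the operators of $M^L$ span a weakly dense subspace of each $\operatorname{Hom}_{\Gamma_L}(L^{\otimes I},L^{\otimes I'})$. Therefore $\Phi_Y$ lies in the von Neumann algebra generated by $\Gamma_L$.

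It follows that, for fixed $(L,Q,\lambda)$, the systems indexed by $(\pi,Y)$ are irreducible and pairwise inequivalent. Each of them determines $(L,Q,\lambda)$ up to isomorphism, by the recovery just proved and the last paragraph of §7. Proposition 8 gives part 2.

### Part 3

Let $M$ be the system of an admissible factor representation, and let $(L,Q,\lambda)$ be its data. Choose $I$ of minimal size with $M(I)\ne0$. All annihilations vanish on $M(I)$. Choose colours $\kappa_i$ such that
$$N=\prod_{i\in I}(p_{\kappa_i})_i\,M(I)\ne0 .$$
Let $I_1\subset I$ be the set of labels with colours of type $\alpha$.

The colour-preserving permutations of $I$ act on $N$. Choose an irreducible submodule $\sigma\otimes\tau$, where $\sigma$ belongs to $I_1$ and $\tau$ to $I\setminus I_1$. Then $\tau=\bigotimes_\rho[Y_\rho]$ for some $Y$. Put
$$W=\bigotimes_{i\in I_1}(v_{\kappa_i}\otimes W_{\kappa_i})\subset M^L(I_1).$$

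**Claim.** $W$ contains a copy of $\sigma$ that is killed by all annihilations.

Consider linear combinations $f$ of words in two kinds of operators:

* colour-preserving permutations of $I_1$;
* operators $(\beta_{\kappa_i})_{ij}(\beta_{\kappa_i})_{ij}^*$, where $i,j\in I_1$ are distinct and $\kappa_j=\bar\kappa_i$.

Each $f$ acts on both $W$ and $N$. We show that if $f$ vanishes on $W$, then it vanishes on $N$.

For each $i\in I_1$ choose new labels $i',i''$, and put
$$B=\prod_{i\in I_1}(\beta_{\kappa_i})_{ii'},\qquad\tilde B=\prod_{i\in I_1}(\beta_{\kappa_i})_{i''i'} .$$
By normal ordering, $B^*f^*fB$ is a scalar, and it is the same scalar in $M$ and in $M^L$. In $M^L$ it is zero. Hence $fB=0$ in $M$.

Given $\xi\in N$, relabel each $i\in I_1$ as $i''$ to obtain a vector $\xi''$. By (S1), (14) and Lemma 10,
$$0=\tilde B^*fB\,\xi''=f\,\tilde B^*B\,\xi''=\pm f\xi .$$

Thus $N$ is a module over the finite-dimensional $C^*$-algebra formed by the operators $f$ on $W$. Every simple module of that algebra occurs in $W$. The operators of the second kind vanish on $N$, so $\sigma$ is a simple module on which they act by zero. Its copy in $W$ is therefore killed by each $(\beta_{\kappa_i})_{ij}^*$. By Lemma 10 it is killed by every annihilation. This proves the claim.

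Take a nonzero pure tensor $\xi\in\sigma\otimes\tau\subset N$. By the claim, there is a vector $\xi^\circ\in(M^L\otimes M^Q\otimes M^Y)(I)$ with the following properties. It is fixed by all $(p_{\kappa_i})_i$, it is killed by all annihilations, and it has the same matrix coefficients as $\xi$ under colour-preserving permutations.

Let $\theta$ be a permutation of $I$, and let $y^{(i)}\in\mathcal A$. If $\theta$ does not preserve colours, then $\langle\theta\prod_iy_i^{(i)}\xi,\xi\rangle=0$. If it does, then
$$\Big\langle\theta\prod_iy^{(i)}_i\,\xi,\ \xi\Big\rangle=\langle\theta\xi,\xi\rangle\prod_i\langle y^{(i)}v_{\kappa_i},v_{\kappa_i}\rangle .$$
The same formulas hold for $\xi^\circ$. Both vectors are killed by annihilations. So normal ordering shows that *every* word has the same matrix coefficient at $\xi$ and at $\xi^\circ$. Hence they generate isomorphic subsystems.

By part 2, the model is a direct sum of irreducible systems from our list. So the given factor representation contains some $T(L,Q,\lambda,\pi,Y)$, and it is therefore a multiple of it.

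### Part 4

Suppose $c,q,\lambda$ vanish on $A_0$. By (11), for $a\in A_0$ the operator $F_{ij}(a)$ kills every vector of $H^{\rm fin}$ with $n_i=n_j=0$. So the representation is $K$-admissible.

Conversely, $K$-admissibility gives $\varphi=1$ on $K$. The asymptotic mean of $F_{ii}(a)$ is $\lambda(a)$. For $i\ne j$, the asymptotic law of $F_{ij}(a)$ has second absolute moment $\|c(a)\|^2+\|q(a)\|^2$. So these vanish for $a\in A_0$. ∎

## 9. Consequences

**Descent to matrix groups.** On a vector of (2) supported on the first $n$ coordinates, the generators with larger labels act as they do on the Fock vacuum. So $\varphi$ is the spherical function of $T(L,Q,\lambda,1,\varnothing)$.

An element $\zeta$ of the kernel of the map from $G$ to the matrix group is central. Hence it equals its distant conjugates, and it acts by the scalar $\varphi(\zeta)$. Thus $T(L,Q,\lambda,\pi,Y)$ descends to the connected matrix group if and only if this spherical representation does.

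*Proof of Corollary 2.* In both cases $A$ is generated by $A_0=\mathbb C$, with imaginary unit $j$, and a central element $h=h^\dagger$. In (a), $h^2=h$. In (b), $h^2=0$.

By part 4, $R(j)$ is complex-linear. Let $L'$ and $L''$ be its eigenspaces for $i$ and $-i$. Write $R(h)=x+\hat c$ with $\hat c$ antilinear. Then $x$ is self-adjoint and preserves $L'$ and $L''$, while $\hat c$ interchanges them. Also $\hat c^{\,2}=-s\,cc^*$, where $c=c(h)$.

(a) The equation $R(h)^2=R(h)$ says that
$$x^2-x=s\,cc^*,\qquad\hat c\,x=(1-x)\,\hat c .$$
Since $L$ is reduced, $\hat c$ is injective. So $L$ is a sum of two-dimensional modules, with $x=\operatorname{diag}(y,1-y)$ on $L'\oplus L''$ and $y\ne0,1$. Such a module is odd if $0<y<1$ and even otherwise. The multiplicities $m(y)$ are arbitrary subject to $\sum m(y)|y(y-1)|<\infty$, and $\Gamma_L=\prod U(m(y))$.

The relations for $q$ force $j_1=-j_2$ and $h_1+h_2=1$ on $Q$. So $Q$ is determined by two numbers $\gamma^+,\gamma^-\ge0$. They are the squared norms of the components of $q(h)$ with $j_1=i$ and $h_1=1,0$ respectively. Condition (1) is automatic, and $\lambda(jh)/2i$ is one free real parameter. The algebra $A$ has four irreducible $*$-representations.

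By (11), the vacuum law of $F_{11}(jh)/2i$ is, up to a shift, that of a sum of independent centred variables. Before centring, these are:

* a geometric variable of mean $\alpha$ for each $y=1+\alpha>1$;
* the negative of such a variable for each $y=-\alpha<0$;
* a Bernoulli variable of mean $1-y$ for each $y\in(0,1)$;
* the difference of two Poisson variables of means $\gamma^+$ and $\gamma^-$.

The representation descends to $U(\infty)\times U(\infty)$ exactly when this law is supported on $\mathbb Z$. The generating functions of these laws are precisely Voiculescu's functions [Vo; O4, (1.2)]
$$e^{\gamma^+(u-1)+\gamma^-(u^{-1}-1)}\prod_k\frac{1+\beta_k^+(u-1)}{1-\alpha_k^+(u-1)}\cdot\frac{1+\beta_k^-(u^{-1}-1)}{1-\alpha_k^-(u^{-1}-1)},$$
with $m(y)$ as stated.

(b) Now $x^2=s\,cc^*$ and $\hat cx=-x\hat c$. So $L$ is even, and it is a sum of two-dimensional modules with $x=\operatorname{diag}(y,-y)$, where $y\ne0$ and $\sum m(y)y^2<\infty$. Again $\Gamma_L=\prod U(m(y))$. The module $Q$ has one parameter $\gamma_2\ge0$, and $\lambda$ has one real parameter $\gamma_1$. The algebra $A$ has two irreducible $*$-representations.

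By (11), the vacuum law of $F_{11}(jh)/2i$ is that of
$$\gamma_1+\sqrt{\gamma_2}\,\chi+\sum_k y_k(|\zeta_k|^2-1).$$
Here $y_k$ lists the numbers $y$ with multiplicity, $\chi$ is a standard real Gaussian, and the $\zeta_k$ are standard complex Gaussians, all independent. Its characteristic function is formula (0.3) of [OV], with $x_k=y_k$. ∎

Theorem 1 also applies to nonsymmetric pairs, such as a product of classical groups with $K$ embedded diagonally. For such pairs, Neretin [Nr, §4] conjectured the type I property and the discrete decomposability of tensor products. In our setting the first is contained in part 3, and the second follows quickly.

**Corollary 11.** The tensor product of two irreducible admissible representations of $G_A$ is a direct sum of irreducible representations.

*Proof.* Its system is a subsystem of $M^{L\oplus L'}\otimes M^{Q\oplus Q'}\otimes M^Y\otimes M^{Y'}$. Split $Q\oplus Q'$ into the Gaussian module generated by $q\oplus q'$ and its orthogonal complement. The complement, together with $M^Y\otimes M^{Y'}$, gives a system with $c=0$. Such a system is a direct sum of systems $M^{Y''}$. Now apply part 2 of Theorem 1. ∎

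## References

[Bo] R. P. Boyer, Infinite traces of AF-algebras and characters of $U(\infty)$, *J. Operator Theory* 9 (1983), 205–236.

[DHR] S. Doplicher, R. Haag, J. E. Roberts, Local observables and particle statistics I, *Comm. Math. Phys.* 23 (1971), 199–230.

[J] P. E. T. Jørgensen, Representations of differential operators on a Lie group, *J. Funct. Anal.* 20 (1975), 105–135.

[Ki] A. A. Kirillov, Representations of the infinite-dimensional unitary group, *Dokl. Akad. Nauk SSSR* 212 (1973), 288–290.

[N1] N. I. Nessonov, The complete classification of representations of the group $GL(\infty)$ containing the identity representation of the unitary subgroup, *Mat. Sb.* 130 (1986), 131–150.

[N2] N. I. Nessonov, A complete classification of the admissible representations of infinite-dimensional classical matrix groups I, II, *Mat. Fiz. Anal. Geom.* 8 (2001), 282–307; 9 (2002), 79–94.

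[N3] N. I. Nessonov, Factor-representation of the group $GL(\infty)$ and admissible representations $GL(\infty)^X$, *Mat. Fiz. Anal. Geom.* 10 (2003), 167–187.

[Nb] K.-H. Neeb, Unitary representations of unitary groups, arXiv:1308.1500.

[Ne] E. Nelson, Analytic vectors, *Ann. of Math.* 70 (1959), 572–615.

[Nr] Yu. A. Neretin, Sphericity and multiplication of double cosets for infinite-dimensional classical groups, arXiv:1101.4759.

[O1] G. I. Olshanski, Unitary representations of the infinite-dimensional classical groups $U(p,\infty)$, $SO_0(p,\infty)$, $Sp(p,\infty)$ and the corresponding motion groups, *Funct. Anal. Appl.* 12 (1978), 185–195.

[O2] G. I. Olshanski, Unitary representations of infinite-dimensional pairs $(G,K)$ and the formalism of R. Howe, *Dokl. Akad. Nauk SSSR* 269 (1983), 33–36; full version in *Representation of Lie Groups and Related Topics*, Gordon and Breach, 1990, 269–463.

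[O3] G. I. Olshanski, Infinite-dimensional classical groups of finite $\mathbb R$-rank: description of representations and asymptotic theory, *Funct. Anal. Appl.* 18 (1984), 22–34.

[O4] G. Olshanski, The problem of harmonic analysis on the infinite-dimensional unitary group, arXiv:math/0109193.

[Ok] A. Okounkov, On the representations of the infinite symmetric group, arXiv:math/9803037.

[OV] G. Olshanski, A. Vershik, Ergodic unitarily invariant measures on the space of infinite Hermitian matrices, *Amer. Math. Soc. Transl. Ser. 2* 175 (1996), 137–175.

[P1] D. Pickrell, Separable representations for automorphism groups of infinite symmetric spaces, *J. Funct. Anal.* 90 (1990), 1–26.

[P2] D. Pickrell, Mackey analysis of infinite classical motion groups, *Pacific J. Math.* 150 (1991), 139–166.

[VK] A. M. Vershik, S. V. Kerov, Characters and factor representations of the infinite unitary group, *Soviet Math. Dokl.* 26 (1982), 570–574.

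[Vo] D. Voiculescu, Représentations factorielles de type II₁ de $U(\infty)$, *J. Math. Pures Appl.* 55 (1976), 1–20.

[W] H. Weyl, *The Classical Groups*, Princeton University Press, 1946.
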